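# Weil classes on abelian eightfolds and on nonsplit abelian sixfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weil classes are algebraic on every abelian eightfold of split Weil type for $\mathbb Q(\sqrt{-3})$. We also prove it for every abelian sixfold of Weil type for $\mathbb Q(\sqrt{-3})$ or $\mathbb Q(i)$, whatever the discriminant. The cycles come from explicit four-term complexes of theta functions on an abelian fourfold, which we deform in noncommutative directions.

## 1. Introduction

Let $K$ be an imaginary quadratic field and $A$ a complex abelian variety of dimension $2n$ with $K\subset \operatorname{End}(A)\otimes\mathbb Q$. Let $V_\pm\subset H^1(A,\mathbb C)$ be the eigenspaces of $K$. One says that $A$ is of *Weil type* if each of them meets $H^{1,0}$ in dimension $n$. Then $\det V_+\oplus\det V_-$ is the complexification of a plane of rational $(n,n)$-classes, the *Weil classes* [W]. They are a basic test case for the Hodge conjecture.

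A polarization $h$ with $k^*h=k\bar k\,h$ for $k\in K$ defines a Hermitian form of signature $(n,n)$ on $H_1(A,\mathbb Q)$. Its determinant in $\mathbb Q^\times/\mathrm{Nm}\,K^\times$ is the *discriminant*. We call $(A,h)$ *split* if the form has an isotropic $K$-subspace of dimension $n$, or equivalently if the discriminant is $(-1)^n$. Up to isogeny, the varieties with given $K$, $n$ and discriminant form one *complete family*. It is parametrized by the $n^2$-dimensional symmetric domain of $SU(n,n)$. For each $K$ and $n$ there are infinitely many such families [vG].

**Previous results.** The Weil classes were known to be algebraic in the following complete families.

- Schoen [S] treated all fourfolds and the split sixfolds for $\mathbb Q(\sqrt{-3})$, and Koike [K] did the same for $\mathbb Q(i)$. Both used Prym varieties.
- Markman [M1] treated all fourfolds and the split sixfolds for every $K$. Other proofs for split fourfolds are discussed in [vGR].

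In dimension eight, Schoen's étale cyclic Pryms depend on 12 parameters, while a complete family has 16. Van Geemen and Verra [vGV] treated a six-dimensional family of quaternionic Pryms. Donagi and Livné [DL] showed that quaternionic Pryms can fill their Shimura variety in only a few cases. Markman's survey [M2] leaves dimension at least eight open. To my knowledge, no complete family of eightfolds and no complete family of nonsplit sixfolds had been settled for any $K$.

**Theorem A.** *For $K=\mathbb Q(\sqrt{-3})$, the Weil classes are algebraic on every abelian eightfold of split Weil type.*

**Theorem B.** *For $K=\mathbb Q(\sqrt{-3})$ and for $K=\mathbb Q(i)$, the Weil classes are algebraic on every abelian sixfold of Weil type, of any discriminant.*

**Corollary C.** *The Hodge conjecture holds for all powers of the very general member of*

1. *each complete family in Theorems A and B;*
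2. *each complete (PEL) family of polarized abelian sixfolds with multiplication by a definite quaternion algebra over $\mathbb Q$ containing $\sqrt{-1}$ or $\sqrt{-3}$.*

Part 2 covers every family of sixfolds with an action of the quaternion group as in [DL], whether or not it consists of Pryms. We do not treat other fields or nonsplit eightfolds. For split eightfolds over $\mathbb Q(i)$ we obtain only a hypersurface in moduli.

**Method and credit.** Following Markman, we start with an object on an abelian fourfold $X$ whose Chern character is a combination of two conjugate exponentials. A variant of Orlov's transform turns it into an object on an eightfold. There are three new ingredients.

1. We deform the object on $X$ itself, in noncommutative directions. This lets us use the involution $-1$ of $X$, and the evenness of second-order theta functions removes obstructions.
2. We do not require semiregularity. The remaining obstructions are absorbed by six noncommutative parameters. A Massey product measures how many of these parameters are reached.
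3. A hypersurface in the moduli of eightfolds already gives all sixfolds, by density of Hecke translates.

The deformations of §2 are a Dolbeault model for those of [BBP, B]. Lemma 2.2 is a form of the semiregularity theorem [BF], proved by a Chern–Weil argument as in [BLM]. Finite symmetry groups were used in this context in [M1, P]. We prove directly what we need from these sources.

## 2. Deformed Dolbeault algebras

Let $T$ be a complex torus with linear coordinates $z^i$. Repeated coordinate indices are summed, and the Koszul sign rule is in force.

Call a Hermitian holomorphic bundle $M$ on $T$ *linear* if its Chern curvature is a constant scalar form $dz^i\wedge\eta_i(M)$. The covariant derivatives $\nabla_i$ along $\partial/\partial z^i$ then satisfy
$$[\nabla_i,\nabla_j]=0,\qquad [\nabla_i,\bar\partial]=\eta_i(M).$$

Let $(R,\mathfrak m)$ be a complete local Noetherian $\mathbb C$-algebra with residue field $\mathbb C$. Tensor products with $R$ are completed. A *datum* $\xi=(\pi,\mu,B)$ consists of a skew matrix $\pi^{ij}$, constant $(0,1)$-forms $\mu^j$ and a constant $(0,2)$-form $B$, all with coefficients in $\mathfrak m$.

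Let $M_1,M_2,M_3$ be linear bundles and write $\eta^k_i=\eta_i(M_k)$. For smooth forms $\phi$ and $\psi$ with values in $\mathcal Hom(M_2,M_1)$ and $\mathcal Hom(M_3,M_2)$, put
$$\phi\star\psi=\sum_{n\ge0}\frac1{n!}\,\pi^{i_1j_1}\cdots\pi^{i_nj_n}(\nabla_{i_1}\cdots\nabla_{i_n}\phi)(\nabla_{j_1}\cdots\nabla_{j_n}\psi),$$
$$\bar\partial_\xi\phi=\bar\partial\phi+\big(\mu^j+\pi^{ij}(\eta^1_i+\eta^2_i)\big)\nabla_j\phi,$$
$$c(M)=B+\mu^j\eta_j(M)+\pi^{ij}\eta_i(M)\eta_j(M).$$

**Lemma 2.1.** *The product $\star$ is associative, $\bar\partial_\xi$ is a derivation of it, and $\bar\partial_\xi^2\phi=c(M_1)\phi-\phi\,c(M_2)$.*

*Proof.* Associativity holds because the $\nabla_i$ are commuting derivations. For the rest we may assume that $\phi,\psi$ are $0$-forms. Commuting $\bar\partial$ through $\exp(\pi^{ij}\nabla_i\otimes\nabla_j)$ gives
$$\bar\partial(\phi\star\psi)-\bar\partial\phi\star\psi-\phi\star\bar\partial\psi=\pi^{ij}(\eta^2_i-\eta^3_i)\,\nabla_j\phi\star\psi-\pi^{ij}(\eta^1_i-\eta^2_i)\,\phi\star\nabla_j\psi .$$
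The $\pi$-term of $\bar\partial_\xi$ has exactly the opposite defect. Finally,
$$\bar\partial_\xi^2=\big(\mu^j+\pi^{ij}(\eta^1_i+\eta^2_i)\big)(\eta^1_j-\eta^2_j),$$
and the mixed terms cancel because $\pi^{ij}\eta^1_i\eta^2_j=\pi^{ij}\eta^2_i\eta^1_j$. ∎

Let $E$ be a finite graded sum of linear bundles. Write $c$ for the diagonal endomorphism with entries $c(M)$, and $\Omega$ for the Chern curvature of $E$. For $\alpha\in A^{0,*}(\mathcal End\,E)\otimes R$ of total degree one, set
$$\Phi(\alpha)=c+\bar\partial_\xi\alpha+\alpha\star\alpha .$$
Lemma 2.1 gives the Bianchi identity $\bar\partial_\xi\Phi+[\alpha,\Phi]_\star=0$.

Let $\nabla=dz^i\nabla_i$. Let $\langle\phi\rangle$ be the constant form obtained by averaging the supertrace of $\phi$ over $T$.

**Lemma 2.2.** *For all $\alpha$ and all $n\ge0$, we have $\ \langle\Phi(\alpha)\star(\Omega+\nabla\alpha)^{\star n}\rangle=\langle c\,\Omega^n\rangle$.*

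*Proof.* Integration by parts and the identity $\pi^{ij}\nabla_i\nabla_j=0$ give $\langle\phi\star\psi\rangle=\langle\phi\psi\rangle$. So $\langle\ \rangle$ is a graded trace for $\star$. It kills the image of the derivation $\mathbf d=\bar\partial_\xi+\nabla$.

We have $\mathbf d^2=[c+\Omega,\ \cdot\ ]$ and $\mathbf d(c+\Omega)=0$. Put
$$F_t=c+\Omega+t\,\mathbf d\alpha+t^2\alpha\star\alpha,\qquad \mathbf d_t=\mathbf d+t[\alpha,\ \cdot\ ]_\star .$$
Then $\mathbf d_tF_t=0$ and $\dot F_t=\mathbf d_t\alpha$. Hence $\langle F_t^{\star(n+1)}\rangle$ does not depend on $t$. Now $F_0=c+\Omega$ and $F_1=\Phi(\alpha)+(\Omega+\nabla\alpha)$. Compare the terms containing exactly $n$ factors $dz^i$. ∎

## 3. Secant complexes and a criterion

Let $(X,L)$ be a principally polarized abelian fourfold and let $\theta=c_1(L)$. Choose coordinates in which $L$ has curvature $\omega=\sum dz^i\wedge d\bar z^i$. Identify $H^2(\mathcal O_X)\cong\mathbb C^6$ with the space of forms $b=b_{ij}\,d\bar z^i\wedge d\bar z^j$, where $b_{ij}$ is skew. Let $G$ be a finite group of automorphisms of $X$ of the form $z\mapsto\pm z+a$.

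Consider a $G$-equivariant holomorphic complex
$$E:\qquad E_0\xrightarrow{\delta_0}E_1\xrightarrow{\delta_1}E_2\xrightarrow{\delta_2}E_3 ,$$
with $E_k$ in degree $k$. We assume that $E_k$ is a linear bundle with $G$-invariant metric, rank $r_k>0$ and curvature $\lambda_k\omega$, where $\lambda_0<\lambda_1<\lambda_2<\lambda_3$.

Let $\mathfrak E=A^{0,*}(\mathcal End\,E)^G$, with differential $D=\bar\partial+[\delta,\ \cdot\ ]$. A form with values in $\mathcal Hom(E_k,E_l)$ has *weight* $l-k$. Its degree is its weight plus its form degree. Nakano vanishing and Serre duality give:

$(*)$ In positive weight, $\bar\partial$-cohomology occurs only in form degree $0$. In negative weight it occurs only in form degree $4$.

**Definition 3.1.** We call $E$ a *secant complex* if the following three conditions hold.

- **(S1)** There is a polynomial $q(\lambda)=(\lambda-m)^2+\nu/4$, with $m,\nu\in\mathbb Q$ and $\nu>0$, such that $\sum_k(-1)^kr_k\,q(\lambda_k)\lambda_k^n=0$ for $n=0,1,2$.
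- **(S2)** $H^2(\mathcal End\,E_k)^G=H^2(\mathcal O_X)\cdot\mathrm{id}$ for each $k$.
- **(S3)** Every invariant holomorphic endomorphism of weight $2$ equals $D\psi$ for some $\psi\in\mathfrak E^1$ with weights $\ge0$.

**Lemma 3.2.** *Let $E$ be a secant complex, and let $\Phi\in\mathfrak E^2$ satisfy $D\Phi=0$.*

*(a) There is $\psi\in\mathfrak E^1$, with weights $-2$ and $-1$, such that $\Phi-D\psi$ has weights $\ge0$.*

*(b) If $\Phi$ has weights $\ge0$ and its weight $0$ part is $\bar\partial$-exact, then $\Phi=D\psi$ for some $\psi$ with weights $\geq 0$.*

*Proof.* The weights of $\Phi$ lie between $-2$ and $2$.

(a) Let $\phi$ be an invariant holomorphic endomorphism of weight $2$. It is $D$-exact by (S3), so
$$\int_X\operatorname{str}(\Phi\phi)\wedge dz^1\wedge\dots\wedge dz^4=0 .$$
Only the weight $-2$ part of $\Phi$ contributes. Since $G$ preserves $dz^1\wedge\dots\wedge dz^4$, Serre duality shows that this part is $\bar\partial$-exact. Subtract $D$ of a primitive. The weight $-1$ part is now a $\bar\partial$-closed $(0,3)$-form, hence exact by $(*)$. Subtract again.

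(b) Remove the weight $0$ part in the same way. Then remove the weight $1$ part, using $(*)$. The remainder is holomorphic of weight $2$, so (S3) applies. ∎

**The Massey product.** Put $Y(E)=\operatorname{Ext}^4(E_3,E_0)^G$. Its elements have degree one in $\mathfrak E$, so they close the three arrows $\delta_k$ into a cycle. Let $E_{\le2}$ be the complex $E_0\to E_1\to E_2$.

Let $y\in Y(E)$. Applying Lemma 3.2(a) to $Dy$ and restricting to $E_3$ shows that $y$ lifts to $\operatorname{Ext}^4(E_3,E_{\le2})$. The lift is unique by $(*)$. Its composite with $\delta_2:E_{\le2}\to E_3[-2]$ is a class
$$\beta(y)\cdot\mathrm{id}\in\operatorname{Ext}^2(E_3,E_3)^G,\qquad \beta(y)\in H^2(\mathcal O_X).$$

Now take a holomorphic family of secant complexes on $X$, parametrized by a complex manifold $\mathcal M$. By $(*)$, the spaces $Y(E)$ form a vector bundle $\mathcal Y\to\mathcal M$ and the construction commutes with base change. We obtain a holomorphic map $\beta:\mathcal Y\to H^2(\mathcal O_X)$, linear on the fibres.

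**Theorem 3.3.** *Let $K=\mathbb Q(\sqrt{-\nu})$, and let $\mathcal D$ be the $16$-dimensional domain of split Weil eightfolds for $K$. Suppose the differential of $\beta$ has rank $\rho$ at some point of $\mathcal Y$. Then the Weil classes are algebraic along a closed analytic subvariety of $\mathcal D$ of dimension at least $10+\rho$.*

## 4. Proof of Theorem 3.3

Let $0\in\mathcal M$ lie under a point where the rank is $\rho$, and let $E$ be the corresponding complex.

### Step 1. Deforming $E$

Let $s=(s_{ij})$ be a symmetric $4\times4$ matrix of variables, and let $y=(y_1,y_2,\dots)$ be linear coordinates on $Y(E)$. Put
$$R=\widehat{\mathcal O}_{\mathcal M,0}[[s,y]],\qquad J=(s,y)\subset R.$$
For $b\in H^2(\mathcal O_X)\otimes J$, define a datum $\xi$ on $X$ by
$$\pi^{ij}=b_{ij},\qquad \mu^j=(s_{ij}-2m\,b_{ij})\,d\bar z^i,\qquad B=q(0)\,b .$$
Then $c(E_k)=q(\lambda_k)b$. On $\mathcal Hom(E_k,E_l)$ we have
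$$\bar\partial_\xi=\bar\partial+\big(s_{ij}+(\lambda_k+\lambda_l-2m)b_{ij}\big)d\bar z^i\,\nabla_j. \tag{1}$$

**Proposition 4.1.** *There exist $b\in H^2(\mathcal O_X)\otimes J$ and $\alpha\in\mathfrak E^1\otimes R$ such that*
$$\alpha\equiv\delta \bmod\mathfrak m,\qquad \Phi(\alpha)=0,\qquad q(\lambda_3)\,b\equiv-\beta(y)\bmod J^2 .$$
*Here $\beta(y)$ denotes the Taylor expansion of $\beta$ along $\mathcal M$, in a formal frame of $\mathcal Y$.*

*Proof.* Trivialize the family smoothly and equivariantly over the formal neighbourhood of $0$. This gives an element $\alpha_{\mathcal M}\equiv\delta$, of weights $0$ and $1$, with $\bar\partial\alpha_{\mathcal M}+\alpha_{\mathcal M}^2=0$. Choose invariant $(0,4)$-forms $\epsilon_i$ representing the basis of $Y(E)$. They give a formal frame of $\mathcal Y$.

Start with $b=0$ and $\alpha=\alpha_{\mathcal M}+\sum y_i\epsilon_i$. Then $\Phi\equiv0\bmod J$.

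Put $J_N=J\mathfrak m^N$. Suppose that $\Phi\equiv0\bmod J_N$, and work modulo $J_{N+1}$. We use three facts.

- The Bianchi identity gives $D\Phi=0$.
- Adding $\psi\in\mathfrak E^1\otimes J_N$ to $\alpha$ adds $D\psi$ to $\Phi$.
- Adding $b'\in H^2(\mathcal O_X)\otimes J_N$ to $b$ adds to $\Phi$ an element with weights $\ge0$, whose weight $0$ part is $(q(\lambda_k)b')_k$.

By Lemma 3.2(a), we can change $\alpha$ so that $\Phi$ has weights $\ge0$. By (S2), its weight $0$ part then has class $(o_k\cdot\mathrm{id})_k$, with $o_k\in H^2(\mathcal O_X)\otimes J_N/J_{N+1}$. Terms of positive weight have zero supertrace. So Lemma 2.2 and (S1) give
$$\sum_k(-1)^kr_k\lambda_k^n\;o_k\wedge\omega^n=\sum_k(-1)^kr_k\lambda_k^n\,q(\lambda_k)\;b\wedge\omega^n=0\qquad(n=0,1,2).$$
Multiplication by $\omega^n$ is injective on $H^2(\mathcal O_X)$ for $n\le2$, by hard Lefschetz. The resulting three Vandermonde equations in four unknowns have a one-dimensional solution space. By (S1), it is spanned by $(q(\lambda_k))_k$. Hence $o_k=q(\lambda_k)\,o$ for a single $o$.

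Replace $b$ by $b-o$. Lemma 3.2(b) now lets us change $\alpha$ so that $\Phi\equiv0\bmod J_{N+1}$. The process converges to a solution of $\Phi(\alpha)=0$. It never alters the weight $-3$ part $\sum y_i\epsilon_i$ of $\alpha$.

Finally write $\alpha=\alpha_{\mathcal M}+\psi$ and read the equation $\Phi=0$ modulo $J^2$. Its negative-weight part shows that the component of $\psi$ from $E_3$ to $E_{\le2}$ is a cocycle for the family over $\mathcal M$. This cocycle lifts $y$. Now take the trace of the $\mathcal End\,E_3$ component of the equation and average over $X$. The term $\bar\partial_\xi\alpha$, the corrections to the ordinary product, and the commutator of weight $0$ terms all drop out. What remains is $r_3q(\lambda_3)b+r_3\beta(y)\equiv0$. ∎

### Step 2. A complex on a family of eightfolds

Let $A=X\times X$, with coordinates $(u,w_0)$, and put $w=w_0+2mu$. Let $\sqrt{-\nu}$ act, up to isogeny, by $(u,w)\mapsto(w,-\nu u)$. Take the polarization $h=\nu\theta_u+\theta_w$, where a subscript names the coordinate.

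Then $A$ is of Weil type. It is split: if $U\subset H_1(X,\mathbb Q)$ is Lagrangian, then $U\oplus U$ is an isotropic $K$-subspace of dimension $4$.

The coordinates $\zeta_\pm=w\pm\sqrt{-\nu}\,u$ diagonalize $K$, and $h$ is proportional to $\sum(d\zeta_+^i\wedge d\overline{\zeta_+^i}+d\zeta_-^i\wedge d\overline{\zeta_-^i})$. Thus $\mathcal D$ is the set of $4\times4$ matrices $Z$ with $Z^*Z<1$. The member $A_Z$ is the real torus $A$ with holomorphic coordinates
$$\zeta_+^j-Z_{ij}\,\overline{\zeta_-^i},\qquad \zeta_-^j-Z_{ji}\,\overline{\zeta_+^i}. \tag{2}$$

On $X\times A$, with coordinates $(z,u,w_0)$, put $z_\pm=z\pm u$. A subscript $\pm$ denotes pullback by $z_\pm$. Write $\omega_{zw}=\sum(dz^i\wedge d\bar w^i+dw^i\wedge d\bar z^i)$, so that $\omega_+-\omega_-=2\omega_{zu}$. Let $\mathcal P$ be the Poincaré bundle in the variables $(z,w_0)$, with curvature $\omega_{zw_0}$. Set
$$N=E_+\otimes E^\vee_-\otimes\mathcal P .$$
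Its summand indexed by $(k,l)$ has curvature $\kappa\,\omega_+-\kappa'\omega_-+\omega_{zw}$, where $\kappa=\lambda_k-m$ and $\kappa'=\lambda_l-m$.

We define a datum $\Xi$ on $X\times A$, using the coordinates $(z_+,z_-,w)$. Take $B=0$, take $\pi$ block diagonal, and take the blocks of $\pi$ and $\mu$ from the table below. For vectors $v,v'$ of $1$-forms we write $(sv)^j=s_{ij}v^i$ and $s(v,v')=s_{ij}v^i\wedge v'^j$, and likewise for $b$. Thus $s(\ ,\ )$ is skew and $b(\ ,\ )$ is symmetric.

| block | $\pi$ | $\mu$ | $\eta$ on the summand $(k,l)$ | contribution to $c$ |
|---|---|---|---|---|
| $z_+$ | $b$ | $s\,d\bar z_+-b\,d\bar w$ | $\kappa\,d\bar z_++\frac12d\bar w$ | $\frac12s(d\bar z_+,d\bar w)+\kappa^2b_+-\frac14b(d\bar w,d\bar w)$ |
| $z_-$ | $-b$ | $s\,d\bar z_-+b\,d\bar w$ | $-\kappa'd\bar z_-+\frac12d\bar w$ | $\frac12s(d\bar z_-,d\bar w)-\kappa'^2b_-+\frac14b(d\bar w,d\bar w)$ |
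| $w$ | $0$ | $s\,d\bar w+\nu b\,d\bar u$ | $d\bar z$ | $s(d\bar w,d\bar z)+\nu\,b(d\bar u,d\bar z)$ |

Since $b_+-b_-=4b(d\bar u,d\bar z)$, the last column sums to
$$c=q(\lambda_k)\,b_+-q(\lambda_l)\,b_- .$$

Let $\phi$ be a form on $X$ with values in $\mathcal End\,E$. Let $\phi_+$ act on the first factor of $N$, and let the graded transpose $\phi^t_-$ act on the second. Comparing the table with (1) shows that both operations carry $\bar\partial_\xi$ to $\bar\partial_\Xi$. The first is a homomorphism for $\star$, the second is an anti-homomorphism, and their images graded-commute. Hence $\tilde\alpha=\alpha_+-\alpha^t_-$ satisfies
$$\Phi(\tilde\alpha)=\Phi(\alpha)_+-\Phi(\alpha)^t_-=0 .$$

Let $R'$ be an Artinian quotient of $R$, and let $\mathrm{pr}:X\times A\to A$ be the projection. View $N$ as $\mathcal Hom(\mathcal O,N)$. Since $c(\mathcal O)=B=0$, Lemma 2.1 shows that
$$\mathcal C_{R'}=\big(\mathrm{pr}_*\mathcal A^{0,*}(N)\otimes R',\ \ \bar\partial_\Xi+\tilde\alpha\,\star\big)$$
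is a complex of sheaves on $A$.

On functions pulled back from $A$, the two blocks of $\pi$ cancel, so $\star$ is the ordinary product. On these functions
$$\bar\partial_\Xi=\bar\partial+(s\,d\bar u-b\,d\bar w)^j\frac{\partial}{\partial u^j}+(s\,d\bar w+\nu b\,d\bar u)^j\frac{\partial}{\partial w^j}.$$
This operator kills the coordinates (2) for
$$Z=s-\sqrt{-\nu}\;b. \tag{3}$$
Its kernel is therefore the structure sheaf of $A_{R'}$, the pullback of the family $(A_Z)$ along (3). Right $\star$-multiplication makes $\mathcal C_{R'}$ a complex of modules over this sheaf.

The terms of $\mathcal C_{R'}$ are flat over $R'$. Modulo $\mathfrak m$, it is the Dolbeault complex computing
$$\mathcal E=R\,\mathrm{pr}_*\big(E_+\otimes E_-^\vee\otimes\mathcal P\big).$$
The $\mathfrak m$-adic filtration shows that $\mathcal C_{R'}$ has coherent cohomology. It is perfect, because its derived restriction $\mathcal E$ to $A$ is perfect. By GAGA we obtain perfect complexes on the abelian schemes $A_{R'}$. They deform $\mathcal E$ and are compatible as $R'$ varies.

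### Step 3. The Chern character

Put $t=\sqrt{-\nu}$. By (S1), the moments $a_n=\sum_k(-1)^kr_k(\lambda_k-m)^n$ satisfy $a_{n+2}=-\frac\nu4a_n$ for $n\le2$. Since $\theta^5=0$, it follows that
$$\operatorname{ch}(E)\,e^{-m\theta}=\gamma e^{t\theta/2}+\bar\gamma e^{-t\theta/2}$$
for some $\gamma\in\mathbb C$. The $\lambda_k$ are distinct, so $\operatorname{ch}(E)\neq0$ and $\gamma\ne0$. Write $\theta_{zw}$ for the class corresponding to $\omega_{zw}$. Grothendieck–Riemann–Roch gives
$$\operatorname{ch}(\mathcal E)=\mathrm{pr}_*\Big[e^{\theta_{zw}}\Big(\gamma^2e^{t\theta_{zu}}+\bar\gamma^2e^{-t\theta_{zu}}+|\gamma|^2\big(e^{t(\theta_z+\theta_u)}+e^{-t(\theta_z+\theta_u)}\big)\Big)\Big].$$

In real symplectic coordinates, $\mathrm{pr}_*e^{\theta_{zw}\pm t\theta_{zu}}$ equals $\bigwedge_{i=1}^8(dw_i\pm t\,du_i)$ up to sign. This is a generator $\Omega_\pm$ of $\det V_\pm$. Completing the square gives
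$$\mathrm{pr}_*e^{\theta_{zw}+t(\theta_z+\theta_u)}=t^4e^{t\theta_u-\theta_w/t}=\nu^2e^{th/\nu}.$$
Therefore
$$\operatorname{ch}_4(\mathcal E)\in\gamma^2\Omega_++\bar\gamma^2\Omega_-+\mathbb Q\,h^4 . \tag{4}$$
In particular, its Weil component is nonzero.

### Step 4. Algebraization

Let $S$ be a smooth quasi-projective arithmetic quotient of $\mathcal D$ carrying the family as an abelian scheme. Formula (3) defines a morphism $\operatorname{Spec}R\to S$.

Its Jacobian has generic rank at least $10+\rho$. The variables $s$ contribute $10$. Next take a nonzero $\rho\times\rho$ minor of the Jacobian of $\beta$. It is homogeneous in $y$. By Proposition 4.1 it is, up to a nonzero constant, the term of lowest order in $y$ of the corresponding minor for $b|_{s=0}$. So the Zariski closure of the image of $\operatorname{Spec}R$ has dimension at least $10+\rho$.

We now use Grothendieck's existence theorem for complexes [L, Proposition 3.6.1]. On a smooth proper $R$-scheme, a compatible system of perfect complexes over the rings $R/\mathfrak m^n$ comes from a perfect complex. Thus $\mathcal E$ extends to a perfect complex on $A_R$.

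This complex descends to a finitely generated subalgebra of the domain $R$. We obtain an irreducible variety $S'\to S$, whose image has dimension at least $10+\rho$, and a perfect complex on $A_{S'}$ with one fibre equal to $\mathcal E$.

The Chern character is locally constant over the connected space $S'(\mathbb C)$. By (4), every fibre carries a nonzero algebraic Weil class. Its pullbacks under $K^\times$ span all the Weil classes.

Finally, the locus in $S$ where the Weil classes are algebraic is a countable union of closed subvarieties, by properness of the components of the relative Hilbert scheme. It therefore contains the closure of the image of $S'$. This proves Theorem 3.3. ∎

## 5. The field $\mathbb Q(\sqrt{-3})$: proof of Theorem A

Write $X=\mathbb C^4/(\mathbb Z^4+\tau\mathbb Z^4)$ and $\mathbf e(x)=e^{2\pi ix}$. Let $\vartheta(z)=\sum_{n\in\mathbb Z^4}\mathbf e(\frac12n^t\tau n+n\cdot z)$. Let $L_{k,a}$ be the line bundle whose sections are the $\mathbb Z^4$-periodic functions satisfying
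$$f(z+\tau n)=\mathbf e\big(-k(\tfrac12n^t\tau n+n\cdot z)-n\cdot a\big)f(z).$$
It has class $k\theta$ and depends only on $a$ modulo $\mathbb Z^4$. The function $\vartheta(z+a)$ is a section of $L_{1,a}$. Translation by $g$ maps $L_{k,a}$ to $L_{k,a+kg}$, and the inversion $\iota$ maps it to $L_{k,-a}$. We use the classical fact that all holomorphic sections of $L_{2,0}$ are even.

### The complex

Let $H=(\frac13\mathbb Z/\mathbb Z)^2\times0\times 0$ and $G=H\rtimes\langle\iota\rangle$. Consider
$$\mathcal O\xrightarrow{\ \delta_0\ }\bigoplus_{a\in H}L_{1,a}\xrightarrow{\ \delta_1\ }\bigoplus_{a\in H}L_{2,a}\xrightarrow{\ \delta_2\ }L_{3,0}.$$
The group acts by substitution, except that $\iota$ acts with an extra sign on the last two terms. The standard metrics $|f|^2\exp(-2\pi k\operatorname{Im}z^t(\operatorname{Im}\tau)^{-1}\operatorname{Im}z)$ are invariant.

Let $\mathcal M\cong\mathbb C^4$ be the space of odd functions $x:H\to\mathbb C$. For $x\in\mathcal M$, define the entries of the three maps as follows:

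- $\mathcal O\to L_{1,a}$ is $\vartheta(z+a)$;
- $L_{1,a}\to L_{2,2a+g}$ is $x(g)\,\vartheta(z+a+g)$;
- $L_{2,a}\to L_{3,0}$ is $\vartheta(z-a)$.

These maps are equivariant. (The middle one is a matrix of Moore type; compare [GP].)

An equivariant map $E_0\to E_2$ is determined by its component $\mathcal O\to L_{2,0}$. That component must be odd, so it vanishes. The same argument applies to maps $E_1\to E_3$. Hence $\delta^2=0$, and (S3) holds trivially.

The summands of each $E_k$ are pairwise non-isomorphic, have the same class, and are permuted transitively. This gives (S2).

For $q(\lambda)=(\lambda-\frac32)^2+\frac34$, the numbers $(-1)^kr_kq(k)$ are $3\cdot(1,-3,3,-1)$. So (S1) holds with $\nu=3$.

By Theorem 3.3, Theorem A follows from the next proposition.

**Proposition 5.1.** *For suitable $\tau$, the map $(x,y)\mapsto\beta_x(y)$ has rank $6$ at some point.*

### A formula for $\beta$

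Work first in the coordinates of §3. On forms with values in $\mathcal Hom(E_3,E)$, let $D=\bar\partial+\delta$. Put $\mathsf A_i=[\nabla_i,D]$. On the $E_k$-component, $\mathsf A_i=k\,d\bar z^i+\nabla_i\delta$. Both $\mathsf A_i$ and $d\bar z^i$ anticommute with $D$, so
$$Q=(\mathsf A_i-2d\bar z^i)(\mathsf A_j-d\bar z^j)$$
commutes with $D$.

Let $\psi$ represent the lift of $y$. Then $D\psi$ has values in $E_3$ and represents $\beta(y)$. The $E_3$-component of $QD\psi=DQ\psi$ gives the following identity in cohomology:
$$2\,d\bar z^i\wedge d\bar z^j\wedge\beta(y)=W_{ij}\,y,\qquad W_{ij}=\delta_2(\nabla_i\delta_1)(\nabla_j\delta_0).$$

Since $\delta^2=0$, the connection terms in $W_{ij}$ cancel. Up to sign, $W_{ij}$ is therefore the invariant holomorphic section
$$\sum_{a,g\in H}x(g)\,\vartheta(z+a-g)\,\partial_i\vartheta(z+a+g)\,\partial_j\vartheta(z+a)$$
of $E_3$. By Serre duality, $y$ is an arbitrary linear functional on such sections. So, up to a fixed linear isomorphism, $\beta$ is the bilinear map $(x,y)\mapsto(y(W_{ij}))_{i,j}$. This description is tensorial in $i,j$, so we may return to the standard coordinates on $\mathbb C^4$.

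We take $y$ to be the coefficient of $\mathbf e(\sigma\cdot z)$, where $\sigma_1=\sigma_2=0$. This coefficient is a sum over triples $n+n'+n''=\sigma$ in $\mathbb Z^4$. Put $v_i=(n_i,n'_i,n''_i)\in\mathbb Z^3$. Up to a constant factor, the summand is
$$\hat x(n'-n)\;n'_in''_j\;\mathbf e\Big(\tfrac12\sum_{k,l}\tau_{kl}\,v_k\cdot v_l\Big),\qquad \hat x(n)=\sum_{g\in H}x(g)\mathbf e(n\cdot g).$$
Here $\hat x$ is an arbitrary odd function of the first two coordinates modulo $3$.

Because $\sigma_1=\sigma_2=0$, the factor $\hat x(n'-n)$ is alternating under permutations of $(n,n',n'')$. We may therefore replace $n'_in''_j$ by $\frac16\det(\mathbf 1,v_i,v_j)$, where $\mathbf 1=(1,1,1)$.

For nonzero $k\in(\mathbb Z/3)^2$, let $[k]$ be the function $x$ with $\hat x=1_k-1_{-k}$. Let $e_{ij}$, for $i<j$, be a basis of $\mathbb C^6$, and put $p_{ij}=\mathbf e(\tau_{ij})$. Up to a constant, the value of our bilinear map at $[k]$ and $\sigma$ is
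$$\sum_{v_1,\dots,v_4}\ \prod_{l}\mathbf e\big(\tfrac12\tau_{ll}|v_l|^2\big)\prod_{i<j}p_{ij}^{\,v_i\cdot v_j}\ \sum_{i<j}\det(\mathbf 1,v_i,v_j)\,e_{ij}. \tag{5}$$
The sum is over vectors $v_l$ with coordinate sum $\sigma_l$, subject to $n'_l-n_l\equiv k_l \bmod 3$ for $l=1,2$.

### Proof of Proposition 5.1

Fix $p_{12}=p_{34}=1$, $p_{13}=p_{23}=2$ and $p_{14}=p_{24}=3$. Let all $\operatorname{Im}\tau_{ll}$ tend to infinity. Denote by $y_3,y_4,y_{34}$ the functionals with $(\sigma_3,\sigma_4)=(1,0),(0,1),(1,1)$.

The shortest vectors dominate (5). They are as follows.

- For $l=1,2$, the vector $v_l$ is $k_l$ times one of $(0,1,-1)$, $(-1,0,1)$, $(1,-1,0)$, where $k_l\in\{0,\pm1\}$.
- For $l=3,4$, it is $0$ if $\sigma_l=0$, and a standard basis vector if $\sigma_l=1$.

On these terms, the first product in (5) is a factor depending on $k$ times a factor depending on $\sigma$. We absorb these factors by rescaling $[k]$ and the functionals. The bilinear map then converges to a bilinear map $C$ given by finite sums. Having rank $6$ somewhere is an open condition, so it suffices to check it for $C$.

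We use cyclic symmetry to fix one vector, which divides all the sums by $3$. Let $j\in\{3,4\}$ and fix $v_j=(1,0,0)$. For the three vectors $v$ listed in the first item, $\det(\mathbf 1,v,v_j)$ takes the values $-2,1,1$, and $v\cdot v_j$ takes the values $0,-1,1$. Put $p=p_{1j}=p_{2j}$ and $\gamma_j=p+p^{-1}-2$, so that $\gamma_3=\frac12$ and $\gamma_4=\frac43$. We find
$$\begin{aligned}
C([1,0],y_j)&=\gamma_j\,e_{1j},\\
C([0,1],y_j)&=\gamma_j\,e_{2j},\\
C([1,1],y_j)&=\gamma_j(\gamma_j+3)(e_{1j}+e_{2j}),\\
C([1,-1],y_j)&=\gamma_j(\gamma_j+3)(e_{1j}-e_{2j})+3\gamma_j(p-p^{-1})\,e_{12}.
\end{aligned}$$

The vector $C([1,0],y_{34})$ lies in the span of $e_{13},e_{14},e_{34}$. Fixing $v_1=(0,1,-1)$, we see that its $e_{34}$-coefficient is
$$\det\big(\mathbf 1,\ (1,2,\tfrac12),\ (1,3,\tfrac13)\big)=\tfrac13 .$$

Now put $x'=[1,1]-(\gamma_3+3)([1,0]+[0,1])$. Then
$$C(x',y_3)=0,\qquad C(x',y_4)=\gamma_4(\gamma_4-\gamma_3)(e_{14}+e_{24}).$$

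Consider the point $x=[1,0]$, $y=y_3+\varepsilon y_4$ with $\varepsilon\ne0$. The image of the differential of $C$ there contains the six vectors
$$C(x,y_3),\quad C(x,y_4),\quad C(x,y_{34}),\quad C([0,1],y),\quad C([1,-1],y),\quad \varepsilon^{-1}C(x',y).$$
As $\varepsilon\to0$, their matrix with respect to $e_{13},e_{14},e_{34},e_{23},e_{12},e_{24}$ becomes triangular with nonzero diagonal. So the rank is $6$ for small $\varepsilon$. This proves Proposition 5.1 and Theorem A. ∎

## 6. The field $\mathbb Q(i)$

**Proposition 6.1.** *For $K=\mathbb Q(i)$, the Weil classes are algebraic along a subvariety of $\mathcal D$ of dimension at least $15$.*

We construct a family of secant complexes for which $\rho\ge5$.

### The complex

Let $\varepsilon=(\frac12,\frac12,\frac12,\frac12)$. Let $G\cong(\mathbb Z/2)^2$ be generated by $\iota$ and translation by $\varepsilon$. Let $\chi$ be the character equal to $-1$ on both generators.

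For $x,x'\in\mathbb C^4$, put $a=(x-x')/2$ and $p=(x+x')/2$. Assume that $a$ and $p$ have free $G$-orbits in $X$. Consider the equivariant maps
$$F:\qquad\mathcal O\xrightarrow{\ \vartheta(z+ga)\ }\bigoplus_{g\in G}L_{1,ga}\xrightarrow{\ \chi(g)\vartheta(z-ga)\ }L_{2,0}\otimes\chi\xrightarrow{\ \text{restriction}\ }(L_{2,0}\otimes\chi)|_{Gp}.$$

As before, $\operatorname{Hom}(F_0,F_2)^G=0$ by evenness. The space $\operatorname{Hom}(F_1,F_3)^G$ has dimension $4$. Up to sign, the coordinates of $\delta_2\delta_1$ in it are
$$\vartheta(x),\quad\vartheta(x+\varepsilon),\quad\vartheta(x'),\quad\vartheta(x'+\varepsilon).$$
Let $\mathcal M\subset\mathbb C^8$ be the four-dimensional manifold where these functions vanish and have independent differentials. Over $\mathcal M$, the sequence $F$ is a complex.

To obtain vector bundles, we apply the functor $\Psi$ of convolution with $L=L_{1,0}$. It is a Fourier–Mukai transform composed with twists by $L$, so it is an autoequivalence. It commutes with translations and with $\iota$. It sends a point sheaf to a translate of $L$. For $k\ge0$, it sends $L_{k,a}$ to a simple semihomogeneous bundle of rank $(k+1)^4$ and slope $\frac k{k+1}\theta$.

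Such a bundle is the direct image of a line bundle under an isogeny [Mu], so it has a linear metric. By simplicity, this metric is unique up to scale. Hence $E=\Psi(F)$ is a complex of linear bundles with invariant metrics. Its ranks are $(1,64,81,4)$ and its slopes are $(0,\frac12,\frac23,1)$. We check the three conditions.

- **(S1)** For $q(\lambda)=(\lambda-\frac35)^2+\frac1{25}$, the numbers $(-1)^kr_kq(\lambda_k)$ are $\frac25(1,-8,9,-2)$. Their moments of orders $0,1,2$ vanish. So $\nu=\frac4{25}$ and $K=\mathbb Q(i)$.
- **(S2)** Each $\operatorname{Ext}^2(E_k,E_k)^G\cong\operatorname{Ext}^2(F_k,F_k)^G$ has dimension $6$, and it contains $H^2(\mathcal O_X)\cdot\mathrm{id}$.
- **(S3)** Move $(x,x')$ off $\mathcal M$ along a path, and trivialize the bundles smoothly and equivariantly. We obtain operators $\bar\partial_t+\delta_t$ with square $\delta_t^2$. Differentiating at $t=0$ gives $\frac d{dt}\delta_t^2=D\psi$, where $\psi$ has weights $0$ and $1$. By the definition of $\mathcal M$, these derivatives fill $\operatorname{Hom}(E_1,E_3)^G$.

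### The map $\beta$

The definition of $\beta$ uses only Yoneda products, so we can compute it on $F$. Since $\Psi$ commutes with translations, it identifies $\operatorname{Ext}^2(\mathcal O_p,\mathcal O_p)=\Lambda^2T_X^*\otimes\det T_X$ with $H^2(\mathcal O_X)$ independently of $p$. The space $Y(E)\cong\operatorname{Ext}^4(\mathcal O_p,\mathcal O)$ is a line.

For a bounded complex $P$ of free modules near $p$, we have $R\operatorname{Hom}(\mathcal O_p,P)=P|_p\otimes\det T_X[-4]$. So we lift $F_{\le2}\to\mathcal O_p[-2]$ to the Koszul resolution of $\mathcal O_p$, and evaluate at $p$ the component $F_0\to\Lambda^2T_X^*$.

The entries $f_g$ of $\delta_0$ and $f'_g$ of $\delta_1$ vanish at $p$, and $\sum_g f'_gf_g=0$. Comparing linear terms shows that the value of this component is $\pm\frac12\sum_g df_g\wedge df'_g$. Hence the line $\beta(Y(E))$ is spanned by
$$\varphi(x,x')=d\vartheta(x)\wedge d\vartheta(x')-d\vartheta(x+\varepsilon)\wedge d\vartheta(x'+\varepsilon).$$
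It remains to find a point where the projectivized map $[\varphi]:\mathcal M\dashrightarrow\mathbb P^5$ has rank $4$.

Write $\vartheta=\vartheta_0+\vartheta_1$, splitting the series by the parity of $\ell=\sum n_i$. Then $\vartheta(z+\varepsilon)=\vartheta_0-\vartheta_1$. So $x$ and $x'$ lie on the surface $\vartheta_0=\vartheta_1=0$, and
$$\tfrac12\varphi=d\vartheta_0(x)\wedge d\vartheta_1(x')+d\vartheta_1(x)\wedge d\vartheta_0(x').$$

Choose $\tau$ with $n^t\tau n=2iN(|n|^2+\ell^2)$, and replace $z$ by $z-3iN(1,1,1,1)$. The coefficient of $\mathbf e(n\cdot z)$ becomes
$$\exp\Big(-2\pi N\Big[\sum_in_i(n_i-1)+\ell(\ell-2)\Big]\Big).$$
Put $u_i=\mathbf e(z_i)$. As $N\to\infty$, we have locally uniform limits
$$\vartheta_0\to1+\sum_{i<j}u_iu_j,\qquad e^{-2\pi N}\vartheta_1\to\sum_iu_i .$$

The limit surface is $\{\sum u_i=0,\ \sum u_i^2=2\}$. On it, the two gradients with respect to $z$ are constant multiples of $u^2=(u_i^2)_i$ and of $u$. They are independent, so the intersection is transverse. By openness, it suffices to prove that
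$$(u,v)\longmapsto[\,u^2\wedge v+u\wedge v^2\,]$$
has generic rank $4$ on pairs of points of the limit surface.

Use the basis $e_0=(1,1,1,1)$, $e_1=(1,1,-1,-1)$, $e_2=(1,-1,1,-1)$, $e_3=(1,-1,-1,1)$. Write $u=\sum_{k=1}^3U_ke_k$ and $v=\sum_{k=1}^3V_ke_k$, so that $U\cdot U=V\cdot V=\frac12$. Then
$$u^2\wedge v+u\wedge v^2=(U\cdot U)\sum_k(V_k-U_k)\,e_0\wedge e_k+2\sum_{(i,j,k)\text{ cyclic}}(U_k-V_k)(U_jV_j-U_iV_i)\,e_i\wedge e_j .$$

Put $U=P+Q$ and $V=P-Q$. Our pairs cover a dense open subset of the irreducible quadric $\{P\cdot Q=0\}\subset\mathbb P^5$, and the map is defined by homogeneous formulas on this quadric. Where all $Q_k\neq0$, the image point determines $[Q]\in\mathbb P^2$ and the ratios $(U_jV_j-U_iV_i)/(U\cdot U)$.

The map to $[Q]$ is a submersion. Its fibre over $Q=(1,1,1)$ is the plane $P_1+P_2+P_3=0$. On this plane the ratios
$$\frac{P_1^2-P_2^2}{P\cdot P+3},\qquad\frac{P_2^2-P_3^2}{P\cdot P+3}$$
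have generically independent differentials, because their leading terms at $P=0$ are non-proportional quadratic forms. So the generic rank is $2+2=4$. Hence $\rho\ge5$ for large $N$, and Theorem 3.3 gives Proposition 6.1. ∎

## 7. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** Let $A$ be a Weil sixfold for one of the two fields. Let $\mathsf V_6$ be its Hermitian space, of determinant $d<0$. Let $\mathsf V_2$ be the Hermitian plane $\langle1,d\rangle$. Then $\mathsf V=\mathsf V_6\oplus\mathsf V_2$ has signature $(4,4)$ and trivial discriminant, so it is split. As $A'$ ranges over the Weil surfaces attached to $\mathsf V_2$, the products $A\times A'$ form a complex curve $\Delta\subset\mathcal D$.

Let $\mathcal Z\subset\mathcal D$ be the locus where the Weil classes are algebraic. It is stable under $SU(\mathsf V)(\mathbb Q)$, because this group acts by $K$-linear isogenies. By Theorem A or Proposition 6.1, it contains a smooth locally closed hypersurface $\mathcal Z_0$.

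The group $SU(\mathsf V)(\mathbb R)$ acts transitively on $\mathcal D$, and the stabilizer of a point acts irreducibly on the tangent space. Hence for some real $g$, the curve $g\Delta$ meets $\mathcal Z_0$ transversally at a point. This condition is open in $g$. By real approximation [PR, Theorem 7.7], $SU(\mathsf V)(\mathbb Q)$ is dense in $SU(\mathsf V)(\mathbb R)$, so we may take $g$ rational. Thus $\Delta$ meets $\mathcal Z$. In other words, the Weil classes of $A\times A'$ are algebraic for some $A'$.

We finish with Schoen's product argument [S]. Let $\Omega_\pm$ and $\Omega'_\pm$ generate the two determinant lines for $A$ and $A'$. The classes $\Omega_\pm\otimes\Omega'_\pm$ are complex combinations of algebraic classes. So are the classes $\Omega'_\mp$, by the Lefschetz $(1,1)$ theorem. Multiply them and push forward to $A$. Since $\int_{A'}\Omega'_+\Omega'_-\ne0$, the result is a nonzero multiple of $\Omega_\pm$. ∎

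**Proof of Corollary C.** Let $A$ be very general of dimension $2n$, and put $V=V_+$.

In case 1, the complexified Hodge group is $SL(V)$, and $H^1(A,\mathbb C)=V\oplus V^*$ [W, vG].

In case 2, let $K$ be $\mathbb Q(i)$ or $\mathbb Q(\sqrt{-3})$, embedded in the quaternion algebra. An element of the algebra that conjugates $K$ exchanges $V_+$ and $V_-$. So $A$ is of Weil type for $K$, and Theorem B applies. The complexified Hodge group is $SO(V)$, and $H^1(A,\mathbb C)=V\otimes\mathbb C^2$ [vGV].

In both cases, the first fundamental theorem of invariant theory shows that the Hodge ring of $A^k$ is generated by classes of degree two and by determinants. The classes of degree two are divisor classes.

In case 1, the determinants span $\det V_\pm\otimes\operatorname{Sym}^{2n}\mathbb C^k$. In case 2, they span $\det V\otimes\operatorname{Sym}^{2n}\mathbb C^{2k}$. A symmetric power is spanned by the pure powers of any Zariski dense set of vectors. So these spaces are spanned by the pullbacks of $\Omega_\pm$ under homomorphisms $A^k\to A$. These are complex combinations of algebraic classes by Theorems A and B. ∎
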